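\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{cor*}{Corollary}
\newtheorem{Step}{Step}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The growth threshold for a priori bounds]{Glueing peaks and the exact growth threshold for a priori bounds in superlinear Dirichlet problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Figueiredo, Lions and Nussbaum \cite{FLN} obtained a priori bounds for the positive solutions of superlinear subcritical Dirichlet problems in convex domains of $\R^N$, under a technical condition on the nonlinearity $f$ which they conjectured to be unnecessary. We disprove this conjecture in every smooth bounded domain, $N\ge3$. For each $p>N/(N-2)$ we give a convex $f$, comparable to $t^p$, which admits an unbounded sequence of positive solutions. Conversely, we prove a priori bounds in every smooth bounded domain, convex or not, when $f(t)=O(t^{N/(N-2)})$. This replaces the Brezis--Turner exponent by the optimal one, and no unbounded factor can be added. Under the monotonicity assumption used in \cite{FLN} for nonconvex domains, we show that the conjecture is true if $N\ge4$ and false if $N=3$.
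\end{abstract}

\maketitle

\section*{Introduction}
Let $N\ge3$ and let $\Omega\subset\R^N$ be a bounded domain with smooth boundary. We study the set of solutions of
\begin{equation}\label{Eq}
\begin{cases}
&\Delta u=f(u)\,,~~u>0\text{ in }\Omega\,,\\
&u=0\text{ on }\partial\Omega\,,
\end{cases}
\end{equation}
where $\Delta=-\mathrm{div}(\nabla\cdot)$ and $f$ is continuous in $[0,+\infty)$. Solutions are taken in $W^{2,r}(\Omega)$ for all finite $r$, so they are classical if $f$ is locally Lipschitz. We say that \eqref{Eq} has \emph{a priori bounds} if its set of solutions is bounded in $L^\infty(\Omega)$. We write
$$
p_0=\frac{N}{N-2}\,,\qquad p_S=\frac{N+2}{N-2}\,,\qquad 2^*=\frac{2N}{N-2}\,,\qquad F(t)=\int_0^tf(s)\,ds\,,
$$
so that $p_0$ is the Serrin exponent and $p_S$ the Sobolev exponent. If $\lambda_1$ is the first Dirichlet eigenvalue of $\Omega$, the natural assumptions of superlinear and subcritical growth are
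\begin{equation}\tag{F1}\label{F1}
\liminf_{t\to+\infty}f(t)/t>\lambda_1\,,
\end{equation}
\begin{equation}\tag{F2}\label{F2}
\lim_{t\to+\infty}f(t)/t^{p_S}=0\,.
\end{equation}

Brezis and Turner \cite{BT} proved a priori bounds under \eqref{F1} when $f(t)=o(t^{\frac{N+1}{N-1}})$. Their exponent is optimal if $f$ is also allowed to depend on $x$ \cite{SoDuke}. Gidas and Spruck \cite{GS} treated the case where $f(t)/t^p$ has a finite positive limit for some $p\in(1,p_S)$, and Souplet \cite{SoUniv} extended this to regularly varying $f$. De Figueiredo, Lions and Nussbaum \cite{FLN} proved a priori bounds for locally Lipschitz $f$ satisfying \eqref{F1}, \eqref{F2} and
\begin{equation}\tag{F3}\label{F3}
\limsup_{t\to+\infty}\frac{tf(t)-\theta F(t)}{t^2f(t)^{2/N}}\le0\quad\text{for some }\theta\in[0,2^*)\,,
\end{equation}
provided that either $\Omega$ is convex or
\begin{equation}\tag{F4}\label{F4}
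t\mapsto f(t)/t^{p_S}\text{ is nonincreasing in }(0,+\infty)\,.
\end{equation}
Note that \eqref{F3} is automatic if $f(t)=o(t^{p_0})$. We refer to \cite{Lions} and \cite[Section 13]{QS} for accounts of these results. They leave two problems open. First, it was conjectured in \cite{FLN} that \eqref{F3} can be dropped (see also \cite{CP,Pardo}). Second, to our knowledge, in a general domain and under a mere growth assumption on $f$, the exponent of \cite{BT} has never been improved (see the discussions in \cite{Sirakov,SoUniv}).

Our starting point is an idea of Mancini and Thizy \cite{MT}, who worked with radial solutions of a planar Moser--Trudinger equation. Seen from the scale of the domain, a high peak is a point source of vanishing mass. It can therefore be glued to a nonzero limiting profile, once the nonlinearity is suitably tuned at large values. In dimension $N\ge3$, a peak of height $\gamma$ has mass of order $(\gamma^{p_0}/f(\gamma))^{(N-2)/2}$. So the mass becomes small as soon as $f$ exceeds the Serrin growth, long before the critical growth is reached. Our first result performs the glueing in this whole range. A solution $u_\infty$ of the Dirichlet problem for $\Delta u=f(u)$ is called \emph{nondegenerate} if $\Delta-f'(u_\infty)$ has trivial kernel in $H^1_0(\Omega)$.

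\begin{thm}[Above the Serrin growth]\label{Thm1}
Let $q\in(1,p_0)$. There exists $L=L(N,q)\ge2$ with the following property. Let $(\gamma_k)_k$ and $(A_k)_k$ be positive sequences such that $\gamma_{k+1}\ge L\gamma_k$ and $A_{k+1}\ge LA_k$. Let $f_0\in C^1(\R)$ satisfy $|f_0'(t)|\le C(1+|t|^{q-1})$ for some $C>0$, and assume that
\begin{equation}\label{Deff}
f=f_0+\sum_{k\ge1}h_k\,,\qquad h_k(t)=A_k\gamma_k^{p_0-q}(t-\gamma_k)_+^q\,,
\end{equation}
is nonnegative in $\R$. Let $\Omega$ be any smooth bounded domain, and let $u_\infty\ge0$ be any nondegenerate solution of $\Delta u=f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$, possibly $u_\infty\equiv0$. Then, for all large $k$, problem \eqref{Eq} has a solution $u_k$ such that
\begin{equation}\label{Concl}
\gamma_k<\max_\Omega u_k\le L\gamma_k\quad\text{and}\quad\|\Delta(u_k-u_\infty)\|_{L^1(\Omega)}=O\big(A_k^{-\frac{N-2}2}\big)\,.
\end{equation}
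In particular, $u_k\to u_\infty$ in $W^{1,r}_0(\Omega)$ for all $r<N/(N-1)$.
\end{thm}

For instance, given $1<q<p_0<p<p_S$ and $\Gamma$ large, the theorem applies to
\begin{equation}\label{Example}
f(t)=\sum_{k\in\mathbb Z}\Gamma^{k(p-q)}(t-\Gamma^k)_+^q\,,
\end{equation}
with $\gamma_k=\Gamma^k$, $A_k=\Gamma^{k(p-p_0)}$ and $u_\infty\equiv0$. This function is convex and $C^1$, and it satisfies the Ambrosetti--Rabinowitz condition $tf\ge(q+1)F$. Since $f(\Gamma t)=\Gamma^pf(t)$, we have $ct^p\le f(t)\le Ct^p$ for $t\ge0$. Thus a single nonlinearity satisfying \eqref{F1} and \eqref{F2} has an unbounded sequence of positive solutions in every smooth bounded domain, and the conjecture of \cite{FLN} is false. For $\lambda>0$ small, the theorem also applies to $\lambda(1+f)$, with the positive limiting profile $u_\infty$ given by the implicit function theorem.

Our second result covers all the remaining growths. It uses no moving planes and needs no geometric assumption.

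\begin{thm}[Up to the Serrin growth]\label{Thm2}
Let $\Omega$ be any smooth bounded domain. Let $f$ be continuous and satisfy \eqref{F1} and $f(t)=O(t^{p_0})$ as $t\to+\infty$. Then \eqref{Eq} has a priori bounds.
\end{thm}

\begin{cor*}
Let $\Omega$ be any smooth bounded domain and let $\omega:[0,+\infty)\to(0,+\infty)$ be nondecreasing. Problem \eqref{Eq} has a priori bounds for every continuous $f$ satisfying \eqref{F1} and $f(t)\le\omega(t)(1+t)^{p_0}$ if and only if $\omega$ is bounded.
\end{cor*}

Indeed, if $\omega$ is unbounded, take $f_0=0$, $u_\infty=0$, $A_k=L^k$ and $\gamma_k$ so large that $\omega(\gamma_k)\ge2A_k$ in Theorem \ref{Thm1}. Then $f(t)\le2A_kt^{p_0}\le\omega(t)t^{p_0}$ in $[\gamma_k,\gamma_{k+1}]$.

The closest earlier work on the negative side is due to Taliaferro \cite{Ta}. He showed that the local and global theory of the inequalities $au^p\le\Delta u\le u^p$, $p_0<p<p_S$, differs from that of the pure power when $a$ is small. Entire solutions with $f$ comparable to $t^p$ also appear in \cite{SoUniv,QSLiou}. Those nonlinearities are pure powers at infinity, so \eqref{Eq} still has a priori bounds for them. Our peaks are modelled on the plasma problem $\Delta v=(v-1)_+^q$ (see \cite{FW}), and we use a dual formulation in the spirit of Berestycki and Brezis \cite{BB}. In the proof of Theorem \ref{Thm2} we evaluate an identity of Rellich--Pohozaev type on well-chosen spheres, a device used for Liouville theorems in \cite{SoAdv,QSLiou}. Here the spheres are chosen by a maximal function and their contribution is absorbed through the Hopf lemma. We do not decide whether convexity can also be removed above the Serrin growth when \eqref{F3} is assumed.

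It remains to discuss the conjecture under \eqref{F4}, which \eqref{Example} does not satisfy. Here the answer depends on the dimension. We set $H(t)=2^*F(t)-tf(t)$.

\begin{thm}[Monotone case]\label{Thm3}
\textup{(i)} Let $f$ be locally Lipschitz in $[0,+\infty)$ and satisfy \eqref{F1}, \eqref{F2} and \eqref{F4}. If $N=3$, assume also that $\liminf_{t\to+\infty}H(t)/t^4>0$. Then \eqref{Eq} has a priori bounds.

\textup{(ii)} Let $N=3$ and $q\in(1,3)$. There exists a locally Lipschitz $f\ge t^q$ satisfying \eqref{F2}, \eqref{F4} and $H(t)\ge ct^{q+1}$ for some $c>0$, such that \eqref{Eq} has an unbounded sequence of solutions in every ball.
\end{thm}

Part (i) applies to $f(t)=t^{p_S}/\log^\alpha(e+t)$ for all $\alpha>0$ and $N\ge3$. Castro and Pardo \cite{CP,Pardo} obtained the range $\alpha>2/(N-2)$. The special role of $N=3$ is the one found by Brezis and Nirenberg \cite{BN}.

\section{Proof of Theorem \ref{Thm1}}\label{Sec1}
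Throughout the paper, $B_x(r)$ is the ball of center $x$ and radius $r$, and $\|\cdot\|_r$ is the $L^r$ norm. We will use several times the elementary inequality
\begin{equation}\label{Interp}
\int|x-y|^{2-N}|\xi(y)|\,dy\le C(N)\,\|\xi\|_1^{2/N}\|\xi\|_\infty^{1-2/N}\,.
\end{equation}

In this section a constant is called \emph{universal} if it depends only on $N$ and $q$. The letter $C$ denotes constants independent of $k$. We may assume that $0\in\Omega$. Moving finitely many $h_j$'s into $f_0$, we may also assume that $\gamma_1\ge2\|u_\infty\|_\infty$. We write $\gamma=\gamma_k$ and define $\mu=\mu_k$ by
\begin{equation}\label{DefMu}
\mu^2A_k\gamma^{p_0-1}=1\,,\quad\text{so that}\quad m_k:=\gamma\mu^{N-2}=A_k^{-\frac{N-2}2}\to0\,.
\end{equation}
We work in $\Omega_k=\mu^{-1}\Omega$ and set $U=u_\infty(\mu\,\cdot)$ and $f_k=f_0+\sum_{j<k}h_j$. If $u(\mu\,\cdot)=U+\gamma v$, the equation $\Delta u=f_k(u)+h_k(u)$ becomes
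\begin{equation}\label{EqV}
\Delta v-\mu^2f'(U)v=g(y,v)+(v-b)_+^q\,,\qquad v\in H^1_0(\Omega_k)\,,
\end{equation}
where $b=1-U/\gamma\in[\frac12,1]$ and
$$
g(y,v)=\frac{\mu^2}\gamma\big(f_k(U+\gamma v)-f_k(U)-f_k'(U)\gamma v\big)\,.
$$
Let $K$ and $K_0$ be the inverses of $\Delta-\mu^2f'(U)$ and of $\Delta$ in $\Omega_k$, with zero Dirichlet condition. Both are symmetric. Let $\bar r=2N/(N+2)$, and let $X$ be the space $L^{\bar r}(\Omega_k)$ with the norm
$$
\|\xi\|=\max(\|\xi\|_1,\|\xi\|_{\bar r})\,.
$$
We begin with linear estimates.

\begin{lem}\label{LemLin}
There exist a universal $C_0\ge1$ and a constant $\eps_0>0$ such that, for large $k$ and all $\xi\in X$,
\begin{equation}\label{Lin1}
\|K\xi\|\le C\mu^{-2}\|\xi\|\,,\qquad\|K\xi\|_{2^*}\le C_0\|\xi\|\,,\qquad\int_{B_0(1)}K\one_{B_0(1)}\,dy\ge\frac1{C_0}\,,
\end{equation}
\begin{equation}\label{Lin2}
\|\one_EK\xi\|\le C_0|E|^{2/N}\|\xi\|\quad\text{if }E\subset\Omega_k\text{ and }|E|\le\eps_0\mu^{-N}\,.
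\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal K$ and $\mathcal K_0$ be the corresponding operators in $\Omega$, and let $V=f'(u_\infty)$. By nondegeneracy, elliptic regularity and the Fredholm alternative, $I-V\mathcal K_0$ is invertible in $L^r(\Omega)$ for $1\le r<\infty$. Hence $\mathcal K=\mathcal K_0(I-V\mathcal K_0)^{-1}$, like $\mathcal K_0$, maps $L^r$ into $L^{r_1}$ whenever $0\le\frac1r-\frac1{r_1}<\frac2N$. So, for $r\in[1,\bar r]$, the operator $\mathcal K-\mathcal K_0=\mathcal K_0V\mathcal K$ maps $L^r$ into $L^{\tilde r}$, where $\frac1{\tilde r}=\frac1r-\frac9{4N}>0$. Rescaling gives the first estimate in \eqref{Lin1} and
\begin{equation}\label{Diff}
\|(K-K_0)\xi\|_{\tilde r}\le C\mu^{1/4}\|\xi\|_r\quad\text{for }r\in[1,\bar r]\,.
\end{equation}
For $r=4N/(2N+5)\in(1,\bar r)$ we have $\tilde r=2^*$, so $K-K_0\to0$ in norm from $X$ to $L^{2^*}$. The kernel of $K_0$ is bounded by the Newtonian kernel and converges to it pointwise. With the Hardy--Littlewood--Sobolev inequality, this gives the rest of \eqref{Lin1}.

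For $r\in\{1,\bar r\}$ we have $\|\one_EK_0\xi\|_r\le C(N)|E|^{2/N}\|\xi\|_r$. This follows from \eqref{Interp} applied to $\one_E$ if $r=1$, and from H\"older's inequality and the $L^{2^*}$ bound if $r=\bar r$. Finally, \eqref{Diff} and H\"older's inequality give
$$
\|\one_E(K-K_0)\xi\|_r\le C(|E|\mu^N)^{\frac1{4N}}|E|^{2/N}\|\xi\|_r\,,
$$
and \eqref{Lin2} follows if $\eps_0$ is small.
\end{proof}

We now fix some universal constants. Let $s=1+1/q\in(\bar r,2)$, and set $Q(\rho)=\int(\rho+\rho^s)\,dy$ for $\rho\ge0$. Let $\rho_0=T\one_{B_0(1)}$, with $T$ so large that $T^2\ge2C_0Q(\rho_0)$. Then \eqref{Lin1} gives
\begin{equation}\label{Test}
\int\rho_0K\rho_0\,dy\ge2Q(\rho_0)\,.
\end{equation}
We set
$$
c_1=\frac{2-s}4\,,\qquad M=1+\frac{4Q(\rho_0)}{c_1}\,,\qquad\eta=\frac{c_1}{4C_0M}<\frac14\,.
$$
We look for a solution of \eqref{EqV} of the form $v=K(\rho+\sigma)$. The source $\rho=(v-b)_+^q$ produces the peak, while $\sigma=g(\cdot,v)$ comes from all the lower levels of $f$. We first solve for $\sigma$.

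\begin{Step}\label{St1}
If $L$ exceeds a universal constant, the following holds for large $k$. There is a $C^1$ map $\rho\mapsto\sigma(\rho)$ from $\{\|\rho\|<2M\}$ to $X$ such that
\begin{equation}\label{Sigma}
\sigma(\rho)=g\big(\cdot,K(\rho+\sigma(\rho))\big)\,,\qquad\sigma(0)=0\,,\qquad\|\sigma'(\rho)\|\le2\eta\,.
\end{equation}
It sends weakly convergent sequences in $\{\|\rho\|\le M\}$ to strongly convergent ones.
\end{Step}

\begin{proof}[Proof of Step \ref{St1}]
Given $\kappa\in(0,1)$, the continuity and the growth of $f_0'$ provide $\tau\in(0,\gamma_1/2)$ and $C_\kappa$ such that
$$
|f_0'(U+z)-f_0'(U)|\le\kappa+C_\kappa(|z|-\tau)_+^{q-1}\quad\text{for all }z\in\R\,.
$$
Using \eqref{DefMu} and $U\le\gamma_j/2$, we obtain
\begin{equation}\label{Dg}
|\partial_vg(y,v)|\le\kappa\mu^2+\sum_{j=0}^{k-1}a_j\,\ell_j^{p_0-q}(|v|-\ell_j)_+^{q-1}\,,
\end{equation}
where
$$
\ell_0=\frac\tau\gamma\,,\quad a_0=\frac{C_\kappa\tau^{q-p_0}}{A_k}\,,\qquad\ell_j=\frac{\gamma_j}{2\gamma}\,,\quad a_j=q2^{p_0-q}\frac{A_j}{A_k}\quad(j\ge1)\,.
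$$
Since $q<p_S$, the map $\mathcal T(\xi)=g(\cdot,K\xi)$ is of class $C^1$ from $X$ to $X$, and it sends weakly convergent sequences to strongly convergent ones.

Let $\|\xi\|\le3M$ and $v=K\xi$. We claim that, for large $k$,
\begin{equation}\label{Weak}
|\{|v|>t\}|\le(3C_0M/t)^{p_0}<\eps_0\mu^{-N}\quad\text{for all }t\ge\ell_0\,.
\end{equation}
The second inequality holds because $\ell_0^{-p_0}=(m_k/\tau)^{p_0}\mu^{-N}$ and $m_k\to0$. Any set $E\subset\{|v|>t\}$ with $|E|\le\eps_0\mu^{-N}$ satisfies $t|E|\le3C_0M|E|^{2/N}$ by \eqref{Lin2}, that is, $|E|\le(3C_0M/t)^{p_0}$. The first inequality follows.

Let $\zeta\in X$ and $\ell\ge\ell_0$. Since $2p_0/N=p_0-1$, we get from \eqref{Lin2} and \eqref{Weak} that
\begin{align*}
\big\|(|v|-\ell)_+^{q-1}K\zeta\big\|&\le(q-1)\int_\ell^\infty(t-\ell)^{q-2}\,\|\one_{\{|v|>t\}}K\zeta\|\,dt\\
&\le(q-1)C_0\|\zeta\|\int_\ell^\infty(t-\ell)^{q-2}\Big(\frac{3C_0M}t\Big)^{p_0-1}dt=C_1\ell^{q-p_0}\|\zeta\|\,.
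\end{align*}
The constant $C_1$ is universal, and it is finite because $1<q<p_0$. By \eqref{Dg} and \eqref{Lin1},
$$
\|\mathcal T'(\xi)\|\le C\kappa+C_1a_0+\frac{C_1q2^{p_0-q}}{L-1}\,,
$$
with $C$ independent of $\kappa$. Choose $L$ so that the last term is at most $\eta/3$, then $\kappa$ small, then $k$ large. This gives $\|\mathcal T'(\xi)\|\le\eta$ for $\|\xi\|\le3M$.

As $\mathcal T(0)=0$, for $\|\rho\|<2M$ the map $\sigma\mapsto\mathcal T(\rho+\sigma)$ is a contraction from $\{\|\sigma\|\le M\}$ into $\{\|\sigma\|\le3M/4\}$. Its fixed point $\sigma(\rho)$ is $C^1$ in $\rho$ by the implicit function theorem, and it satisfies \eqref{Sigma}. If $\rho_n\rightharpoonup\rho$ and, along a subsequence, $\sigma(\rho_n)\rightharpoonup\sigma$, then $\sigma(\rho_n)\to\mathcal T(\rho+\sigma)$ strongly. By uniqueness, $\sigma=\sigma(\rho)$.
\end{proof}

We write $v(\rho)=K(\rho+\sigma(\rho))$ and $\mathcal C=\{\rho\in L^s(\Omega_k):\rho\ge0,\ Q(\rho)\le M\}$. Since $\rho^{\bar r}\le\rho+\rho^s$, we have
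\begin{equation}\label{NormQ}
\|\rho\|\le\max\big(Q(\rho),Q(\rho)^{1/\bar r}\big)\le M\quad\text{and}\quad\|\rho\|^2\le MQ(\rho)\quad\text{in }\mathcal C\,.
\end{equation}

\begin{Step}\label{St2}
There exists $\rho\in\mathcal C\setminus\{0\}$ such that $\rho=(v(\rho)-b)_+^q$.
\end{Step}

\begin{proof}[Proof of Step \ref{St2}]
All integrals are over $\Omega_k$. Let $\hat g(y,v)=\int_0^vg(y,z)\,dz$ and
$$
\Psi(\rho)=\frac12\int\rho K\rho-\frac12\int\sigma K\sigma+\int\hat g\big(\cdot,K(\rho+\sigma)\big)\,,\qquad\sigma=\sigma(\rho)\,.
$$
The partial derivative of this expression in $\sigma$ vanishes by \eqref{Sigma}. So $\Psi$ is $C^1$, $\Psi(0)=0$ and $\Psi'(\rho)\zeta=\int v(\rho)\zeta$. We set
$$
J(\rho)=\int\Big(b\rho+\frac{|\rho|^s}s\Big)-\Psi(\rho)\,,\qquad P(\rho)=J'(\rho)\rho=\int(b\rho+|\rho|^s)-\int\rho\,v(\rho)\,.
$$
Let $\rho\in\mathcal C$. By \eqref{Lin1}, \eqref{Sigma} and \eqref{NormQ}, each of the quantities
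$$
\int\rho K\sigma(\rho)\,,\qquad\int\rho K(\sigma'(\rho)\rho)\,,\qquad2\Psi(\rho)-\int\rho K\rho
$$
has absolute value at most $2\eta C_0\|\rho\|^2\le c_1Q(\rho)/2$. Moreover $b$, $2/s-1$ and $2-s$ are all at least $2c_1$. Therefore
\begin{equation}\label{Nehari}
2J(\rho)-P(\rho)\ge c_1Q(\rho)\quad\text{and}\quad P'(\rho)\rho-2P(\rho)\le-c_1Q(\rho)\,.
\end{equation}
In particular, for $\rho\ne0$, the function $t\mapsto t^{-2}P(t\rho)$ is strictly decreasing as long as $t\rho\in\mathcal C$. Also $P(\rho)\ge Q(\rho)/2-2C_0\|\rho\|^2$. Since $\bar r<2$, \eqref{NormQ} gives $c_2>0$ such that $P(\rho)>0$ when $0<Q(\rho)\le c_2$.

Let $\mathcal N=\{\rho\in\mathcal C\setminus\{0\}:P(\rho)=0\}$. As $\frac d{dt}J(t\rho)=P(t\rho)/t$, we have shown the following.
\begin{itemize}
\item[(a)] If $\rho\in\mathcal C\setminus\{0\}$ and $P(\rho)\le0$, then $t\rho\in\mathcal N$ for some $t\in(0,1]$.
\item[(b)] If $\rho\in\mathcal N$ and $t\rho\in\mathcal C$, then $J(t\rho)\le J(\rho)$.
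\end{itemize}
By \eqref{Test} we have $P(\rho_0)<0$ and $J(t\rho_0)\le2Q(\rho_0)$ for $t\in[0,1]$. So $\mathcal N\ne\emptyset$, and there is a minimizing sequence $(\rho_n)_n$ for $J$ in $\mathcal N$ with $J(\rho_n)\le2Q(\rho_0)$. By \eqref{Nehari}, $c_2\le Q(\rho_n)\le M-1$.

Up to a subsequence, $\rho_n\rightharpoonup\bar\rho$ in $L^s$, with $Q(\bar\rho)\le M-1$. The operator $K$ is compact from $L^s$ to $L^{2^*}$. By Step \ref{St1}, both $\Psi$ and $\rho\mapsto\int\rho\,v(\rho)$ are thus weakly continuous in $\mathcal C$. Hence $\int\bar\rho\,v(\bar\rho)\ge c_2/2$, so $\bar\rho\ne0$, and $P(\bar\rho)\le0$. By (a) there is $t\le1$ with $\rho:=t\bar\rho\in\mathcal N$. By (b),
$$
J(\rho)\le\liminf J(t\rho_n)\le\liminf J(\rho_n)\,.
$$
So $\rho$ minimizes $J$ in $\mathcal N$, and $Q(\rho)<M$.

Let $\xi\ge0$ be in $L^s$ and $\rho_\eps=\rho+\eps(\xi-\rho)$. Since $P(t\rho)$ changes sign at $t=1$, there exist $t_\eps\to1$ as $\eps\to0^+$ such that $t_\eps\rho_\eps\in\mathcal N$. Then $J(t_\eps\rho_\eps)\ge J(\rho)\ge J(t_\eps\rho)$. Dividing the difference by $\eps$ and passing to the limit, we get
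$$
\int\big(b+\rho^{1/q}-v(\rho)\big)(\xi-\rho)\ge0\,.
$$
Thus $b+\rho^{1/q}\ge v(\rho)$ a.e., with equality where $\rho>0$. This is the claimed equation.
\end{proof}

The function $v=v(\rho)$ solves \eqref{EqV}. It is bounded and continuous because the equation is subcritical. We still have to check that the peak stays below the next level $\gamma_{k+1}$.

\begin{Step}\label{St3}
There is a universal $S_0$ such that $\|v\|_\infty\le S_0$ for large $k$.
\end{Step}

\begin{proof}[Proof of Step \ref{St3}]
The constants $C_2,C_3,C_4$ below are universal. Let $S=\|v\|_\infty$, and assume that $S\ge1$. In \eqref{Dg} we have $\ell_j\le1$ and, since $L\ge2$, $\sum a_j\le1+q2^{p_0-q}$ for large $k$. So \eqref{EqV} gives $|\Delta v|\le C_2S^q$. By Kato's inequality, the extension of $|v|$ by zero satisfies $\Delta|v|\le C_2S^q$ in $\R^N$. Since $\|v\|_{2^*}\le2C_0M$, the mean value inequality yields
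$$
S\le C_3\big(R^{-\frac{N-2}2}+R^2S^q\big)\quad\text{for all }R>0\,.
$$
Taking $R^2=S^{1-q}/(2C_3)$, we get $S\le C_4S^{(q-1)(N-2)/4}\le C_4S^{1/2}$.
\end{proof}

We now conclude. We require also that $L\ge S_0+1$, and we define $u_k$ by $u_k(\mu\,\cdot)=U+\gamma v$. Then $u_k\le L\gamma_k\le\gamma_{k+1}$, so that $\Delta u_k=f_k(u_k)+h_k(u_k)=f(u_k)\ge0$. Since $\rho\ne0$, we have $v>b$ somewhere, that is, $\max u_k>\gamma_k$. By the maximum principle, $u_k>0$ in $\Omega$. Finally, \eqref{EqV} and the first estimate in \eqref{Lin1} give $\|\Delta v\|_1\le C$. Hence
$$
\|\Delta(u_k-u_\infty)\|_{L^1(\Omega)}=m_k\|\Delta v\|_1\le Cm_k\,.
$$
This proves \eqref{Concl} and Theorem \ref{Thm1}.\qed

\section{Proof of Theorem \ref{Thm2}}\label{Sec2}
From now on, $c$ and $C$ denote positive constants depending only on $\Omega$ and $f$. Let $\delta=\mathrm{dist}(\cdot,\partial\Omega)$, let $\pi(x)$ be a point of $\partial\Omega$ nearest to $x$, and let $\nu$ be the outer normal. The Green function of $\Omega$ satisfies the classical estimates
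\begin{equation}\label{Green}
c\,\delta(x)\delta(y)\le G(x,y)\le C\min\Big(\frac1{|x-y|^{N-2}},\frac{\delta(x)\delta(y)}{|x-y|^N}\Big)\,.
\end{equation}
Any solution $u$ of \eqref{Eq} satisfies the Pohozaev identity
\begin{equation}\label{Poho}
\int_\Omega H(u)\,dx=\int_\Omega\big(2^*F(u)-|\nabla u|^2\big)dx=\frac1{N-2}\int_{\partial\Omega}|\nabla u|^2\,x\cdot\nu\,dS\,.
\end{equation}
By \eqref{F1}, $f(t)\ge\lambda t-C$ for some $\lambda>\lambda_1$. Testing \eqref{Eq} against the first eigenfunction therefore gives
\begin{equation}\label{L1d}
\int_\Omega|f(u)|\,\delta\,dx\le C\,.
\end{equation}

Let $f$ be as in Theorem \ref{Thm2}, and fix $\kappa\ge0$ such that $f+\kappa\ge1$. Given a solution $u$, we set $\rho=f(u)+\kappa$ and $w=\int_\Omega G(\cdot,y)\rho(y)\,dy$. Then
\begin{equation}\label{PropW}
w\ge u\,,\qquad w\ge c\,\delta\,,\qquad\|w-u\|_{C^1(\bar\Omega)}\le C\,,\qquad1\le\rho\le C(1+w)^{p_0}\,.
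\end{equation}
Given $\Lambda\ge1$, we say that $x\in\Omega$ is \emph{$\Lambda$-good} if
\begin{equation}\label{Good}
\int_{\Omega\cap B_x(s)}\rho\,\delta\,dy\le\Lambda s\quad\text{for all }s>0\,.
\end{equation}
The next lemma shows that there is no peak near such a point.

\begin{lem}\label{LemGood}
There exists $C_\Lambda$, depending only on $\Omega$, $f$ and $\Lambda$, such that at every $\Lambda$-good point $x$ we have
$$
|\nabla u(x)|^2+|F(u(x))|\le C_\Lambda\min\big(\delta(x)^{2-2N},\,1+|\nabla u(\pi(x))|^2\big)\,.
$$
\end{lem}

\begin{proof}
Let $d=\delta(x)$ and $\eps\in(0,\frac14)$. By \eqref{Good}, the integral of $\rho$ is at most $2\Lambda\eps$ in $B_x(\eps d)$, and at most $\Lambda$ in $B_x(d/2)$. Let $z$ maximize $(\eps d-|z-x|)^{N-2}w(z)$ in $B_x(\eps d)$, and let $R=(\eps d-|z-x|)/2$. Then $w\le2^{N-2}w(z)$ in $B_z(R)$.

We split the Green integral for $w(z)$ into three parts. In $B_z(R)$ we use \eqref{Interp}, \eqref{PropW} and $p_0(1-2/N)=1$. In $B_x(d/2)\setminus B_z(R)$ we use $G(z,y)\le CR^{2-N}$. Outside $B_x(d/2)$ we use $G(z,y)\le Cd\,\delta(y)|x-y|^{-N}$ and apply \eqref{Good} on dyadic annuli. We obtain
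$$
w(z)\le C(\Lambda\eps)^{2/N}(1+w(z))+C\Lambda R^{2-N}+C\Lambda d^{2-N}\,.
$$
Fix $\eps$ such that $C(\Lambda\eps)^{2/N}\le\frac12$. Then $R^{N-2}w(z)\le C_\Lambda$, and by the choice of $z$,
\begin{equation}\label{SupW}
w\le C_\Lambda d^{2-N}\quad\text{in }B_x(\eps d/2)\,.
\end{equation}
In this ball, \eqref{PropW} and \eqref{SupW} give $w^{p_0-1}\le C_\Lambda d^{-2}$ and $0\le\Delta w\le C_\Lambda d^{-2}w$. By the Harnack inequality and interior gradient estimates,
$$
w(x)\le C_\Lambda\inf_{B_x(\eps d/4)}w\qquad\text{and}\qquad|\nabla w(x)|\le C_\Lambda\frac{w(x)}d\,.
$$
Consequently, at the point $x$,
\begin{equation}\label{Dens}
|\nabla u|^2+|F(u)|\le C\big(1+|\nabla w|^2+w^{p_0+1}\big)\le C_\Lambda\Big(1+\frac{w(x)^2}{d^2}\Big)\,.
\end{equation}
Now compare the superharmonic function $w$ with the radial harmonic function in $B_x(d)\setminus B_x(\eps d/4)$ which equals $\inf_{B_x(\eps d/4)}w$ on the inner sphere and $0$ on the outer one. Both functions vanish at $\pi(x)$, so $w(x)/d\le C_\Lambda|\nabla w(\pi(x))|$. Together with \eqref{PropW}, \eqref{SupW} and \eqref{Dens}, this proves the lemma.
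\end{proof}

\begin{Step}\label{StBdry}
Every solution satisfies
\begin{equation}\label{Bdry}
\mathcal B:=\int_{\partial\Omega}|\nabla u|^2dS\le C\qquad\text{and}\qquad\int_\Omega\rho\,dx\le C\,.
\end{equation}
\end{Step}

\begin{proof}[Proof of Step \ref{StBdry}]
Fix $r_0>0$ such that $\nu(\xi)\cdot\nu\ge\frac12$ on $\partial\Omega\cap B_\xi(2r_0)$ for all $\xi\in\partial\Omega$. Let $\xi\in\partial\Omega$ and $\nu_0=\nu(\xi)$. Since $f$ does not depend on $x$, the vector field
$$
Y=(\nu_0\cdot\nabla u)\nabla u-\Big(\frac12|\nabla u|^2-F(u)\Big)\nu_0
$$
is divergence free. On $\partial\Omega$ we have $Y\cdot\nu=\frac12|\nabla u|^2\nu_0\cdot\nu$. Hence, for a.e. $r\in(r_0,2r_0)$,
\begin{equation}\label{Rellich}
\int_{\partial\Omega\cap B_\xi(r_0)}|\nabla u|^2dS\le6\int_{\Omega\cap\partial B_\xi(r)}\big(|\nabla u|^2+|F(u)|\big)dS\,.
\end{equation}
Let $\beta$ be the image of the measure $\rho\,\delta\,dy$ under $y\mapsto|y-\xi|$. By \eqref{L1d}, it is a measure on $\R$ of mass at most $C$. By the weak type inequality for the Hardy--Littlewood maximal function, there is $\Lambda=\Lambda(\Omega,f)$ such that the set
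$$
I=\big\{r\in(r_0,2r_0):\beta\big((r-s,r+s)\big)\le\Lambda s\text{ for all }s>0\big\}
$$
has measure at least $r_0/2$. Every $x\in\Omega$ with $|x-\xi|\in I$ is $\Lambda$-good.

We integrate \eqref{Rellich} over $r\in I$. Given a small $t>0$, we use the second bound of Lemma \ref{LemGood} in $\{\delta<t\}$ and the first one elsewhere. This gives
\begin{align*}
\int_{\partial\Omega\cap B_\xi(r_0)}|\nabla u|^2dS&\le C\int_{\{\delta<t\}}\big(1+|\nabla u(\pi(x))|^2\big)dx+Ct^{2-2N}\\
&\le Ct(1+\mathcal B)+Ct^{2-2N}\,.
\end{align*}
Covering $\partial\Omega$ by finitely many such balls and then fixing $t$ small, we get $\mathcal B\le C$. Finally, $\int_\Omega\rho\,dx=\int_{\partial\Omega}|\nabla w|\,dS\le C$.
\end{proof}

Assume now by contradiction that there are solutions $u_n$ with $\gamma_n=\max u_n=u_n(x_n)\to+\infty$ and $x_n\to x_\infty$. Let $\rho_n$ and $w_n$ be the associated functions, and let $D_n(t)=|\{u_n>t\}|$.

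\begin{Step}\label{StDist}
There exist $t_0,c_0>0$ such that, for large $n$,
\begin{equation}\label{Dist}
D_n(t)\le Ct^{-p_0}\ \text{ for }t>0\,,\qquad D_n(t)\ge ct^{-p_0}\ \text{ for }t_0\le t\le c_0\gamma_n\,.
\end{equation}
\end{Step}

\begin{proof}[Proof of Step \ref{StDist}]
The upper bound follows from \eqref{Bdry} and the weak type estimate for the Newtonian potential. Let $\mu_n=\gamma_n^{-1/(N-2)}$. Since $\rho_n\le C\gamma_n^{p_0}$, we get from \eqref{Interp} and \eqref{Bdry} that
$$
\gamma_n\le w_n(x_n)\le C\gamma_n\Big(\int_{\Omega\cap B_{x_n}(R\mu_n)}\rho_n\,dy\Big)^{2/N}+CR^{2-N}\gamma_n\,.
$$
So, for a fixed large $R$,
\begin{equation}\label{Mass}
\int_{\Omega\cap B_{x_n}(R\mu_n)}\rho_n\,dy\ge c\,.
\end{equation}
Let $h\in C^2(\bar\Omega)$ be nonnegative and harmonic. Then $\int_\Omega\rho_nh\,dy=\int_{\partial\Omega}|\nabla w_n|h\,dS$, so \eqref{Mass} and \eqref{Bdry} give $h(x_\infty)\le C\|h\|_{L^2(\partial\Omega)}$. This cannot hold for all such $h$ at a boundary point. Hence $x_\infty\in\Omega$.

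Near $x_\infty$ we have $G(x,y)\ge c|x-y|^{2-N}$. By \eqref{Mass} and \eqref{PropW}, we deduce that $u_n(x)\ge c(\mu_n+|x-x_n|)^{2-N}-C$ in a fixed ball around $x_\infty$. The lower bound in \eqref{Dist} follows.
\end{proof}

We can now finish the proof. We may assume that $f\ge0$ in $[t_0,+\infty)$. Talenti's inequality \cite{Talenti}, which follows from the coarea formula and the isoperimetric inequality, states that
$$
c(N)\,D_n(t)^{2-\frac2N}\le-D_n'(t)\int_{\{u_n>t\}}f(u_n)\,dx\quad\text{for a.e. }t\in(0,\gamma_n)\,.
$$
We have $p_0(2-2/N)=p_0+1$. So \eqref{Bdry} and \eqref{Dist} give $-D_n'(t)\ge ct^{-p_0-1}$ for a.e. $t\in[t_0,c_0\gamma_n]$, and
$$
\int_{t_0}^{c_0\gamma_n}\frac{f(t)}{t^{p_0+1}}\,dt\le C\int_{\{u_n>t_0\}}f(u_n)\,dx\le C\,.
$$
Thus $f(t)t^{-p_0-1}$ is integrable at infinity. By \eqref{Dist} and dominated convergence,
$$
\int_\Omega F(u_n)\,dx=\int_0^{\gamma_n}f(t)D_n(t)\,dt\le C+C\gamma_n\int_{t_0}^{\gamma_n}\frac t{\gamma_n}\,\frac{f(t)}{t^{p_0+1}}\,dt=o(\gamma_n)\,.
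$$
Then \eqref{Poho} and \eqref{Bdry} give $\|\nabla u_n\|_2^2=o(\gamma_n)$. On the other hand, by the Sobolev inequality and \eqref{Dist},
$$
\|\nabla u_n\|_2^2\ge c\,\gamma_n^2D_n(c_0\gamma_n)^{1/p_0}\ge c\,\gamma_n\,.
$$
This contradiction proves Theorem \ref{Thm2}.\qed

\section{Proof of Theorem \ref{Thm3}}\label{Sec3}
We start with part (i). By \eqref{F1} and \eqref{F4}, $f>0$ in $(0,+\infty)$. Moreover $H(0)=0$ and $H'=p_Sf-tf'\ge0$ a.e., so $H$ is nonnegative and nondecreasing. We use the following boundary estimate from \cite{FLN} (see also the proof of \cite[Theorem 13.1]{QS}): if $f$ is locally Lipschitz and satisfies \eqref{F1} and \eqref{F4}, there exist $d,C>0$ such that all solutions of \eqref{Eq} satisfy $u\le C$ in $\{\delta\le4d\}$.

Let $u$ be a solution and let $m=\int_\Omega f(u)\delta\,dx$. By \eqref{L1d} and \eqref{Green}, $m\le C$ and $u\ge c_0m$ in $\{\delta\ge d\}$, for some $c_0=c_0(\Omega,f)>0$. Testing \eqref{Eq} against the torsion function gives $\|u\|_1\le Cm$. We also have $f(0)\le Cm$, because $\inf f>0$ if $f(0)>0$. Thus $0\le\Delta u\le C(m+u)$ in $\{\delta<4d\}$. By the local maximum principle and elliptic estimates up to the boundary, $|\nabla u|\le Cm$ on $\partial\Omega$. Integrating \eqref{Eq} and using \eqref{Poho}, we get
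\begin{equation}\label{Upper}
\int_\Omega f(u)\,dx\le Cm\qquad\text{and}\qquad\int_\Omega H(u)\,dx\le Cm^2\,.
\end{equation}
The next lemma is a Harnack type inequality. Its proof uses moving spheres, following Li and Zhang \cite{LZ}.

\begin{lem}\label{LemSph}
Let $\gamma=\max u=u(x_0)$, and define $\ell$ by $\gamma(\ell/d)^{N-2}=c_0m/2$. If $\gamma$ is large, then
$$
u(y)\ge c\,m\,|y-x_0|^{2-N}\quad\text{for }\ell\le|y-x_0|\le d\,.
$$
\end{lem}

\begin{proof}
For large $\gamma$ we have $\delta(x_0)>4d$ and $\ell<d/2$. Let $x\in B_{x_0}(d)$ and $\lambda\in(0,\ell]$. In the annulus $\mathcal A_\lambda=\{\lambda<|y-x|<d\}$ we set
$$
u_\lambda(y)=\chi\,u\Big(x+\lambda^2\frac{y-x}{|y-x|^2}\Big)\,,\qquad\chi=\Big(\frac\lambda{|y-x|}\Big)^{N-2}\le1\,.
$$
By \eqref{F4}, $\Delta u_\lambda=\chi^{p_S}f(u_\lambda/\chi)\le f(u_\lambda)$. So $\Delta(u-u_\lambda)\ge V_\lambda(u-u_\lambda)$, where $|V_\lambda|$ is bounded by the Lipschitz constant of $f$ in $[0,\gamma]$. We have $u=u_\lambda$ on the inner sphere, and $u>u_\lambda$ on the outer one by the choice of $\ell$.

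Consider the set of $\lambda\in(0,\ell]$ such that $u\ge u_\lambda$ in $\mathcal A_\lambda$. It is closed. It also contains all small $\lambda$. Indeed, for some $r_1>0$, the function $r\mapsto r^{(N-2)/2}u(x+r\theta)$ is increasing in $(0,r_1]$ for all unit vectors $\theta$. This gives the inequality for $|y-x|\le r_1$, while $u_\lambda\to0$ uniformly for $|y-x|\ge r_1$. Finally, the set is open. If $\lambda$ belongs to it, then $u>u_\lambda$ in $\mathcal A_\lambda$ by the strong maximum principle. For $\lambda'$ close to $\lambda$, the set $\{u<u_{\lambda'}\}$ thus has small measure, and it is empty by the maximum principle in sets of small measure. We conclude that $u\ge u_\ell$ in $\mathcal A_\ell$.

Differentiating this inequality on the inner sphere gives $\theta\cdot\nabla u\ge-\frac{N-2}{2\ell}u$ at $x+\ell\theta$. As $x$ and $\theta$ are arbitrary, $|\nabla\log u|\le\frac{N-2}{2\ell}$ in $B_{x_0}(\ell)$, so $u\ge c\gamma$ there. The inequality $u\ge u_\ell$ with $x=x_0$ now gives the lemma.
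\end{proof}

\begin{Step}\label{StI}
Part \textup{(i)} holds.
\end{Step}

\begin{proof}[Proof of Step \ref{StI}]
Assume that $\gamma\to+\infty$ along a sequence of solutions. We insert Lemma \ref{LemSph} in \eqref{Upper}, use the monotonicity of $H$, and change variables by $t=cm|y-x_0|^{2-N}$. Since $m\le C$, we get
\begin{equation}\label{Key}
\int_C^{c\gamma}\frac{H(t)}{t^{p_0+1}}\,dt\le Cm^{2-p_0}\,.
\end{equation}
If $N\ge4$, then $p_0\le2$, so $H(t)t^{-p_0-1}$ is integrable at infinity. Now $(t^{-2^*}F)'=-t^{-2^*-1}H$, and $t^{-2^*}F\to0$ by \eqref{F2}. Since $2^*=2p_0$,
$$
F(t)=t^{2p_0}\int_t^\infty\frac{H(s)}{s^{2p_0+1}}\,ds\le t^{p_0}\int_t^\infty\frac{H(s)}{s^{p_0+1}}\,ds=o(t^2)\,.
$$
This contradicts \eqref{F1}.

If $N=3$, then \eqref{Key} and the assumption on $H$ give $m\gamma\le C$. But \eqref{Interp}, \eqref{Upper} and \eqref{F2} give $\gamma=o(m^{2/3}\gamma^{5/3})$, that is, $m\gamma\to+\infty$. This is again a contradiction.
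\end{proof}

We turn to part (ii), which we prove by shooting from the height of the peak, as in \cite{MT}. Let $N=3$, $q\in(1,3)$ and
$$
f(t)=t^q+a(t)t^5\quad\text{for }t\ge0\,,
$$
where $a$ is positive, nonincreasing, continuous, piecewise smooth and equal to $1$ in $[0,1]$. Then \eqref{F4} holds, and
\begin{equation}\label{FormH}
H(t)=\frac{5-q}{q+1}\,t^{q+1}-\int_0^ts^6a'(s)\,ds\ge\frac{5-q}{q+1}\,t^{q+1}\,.
\end{equation}
We extend $f$ as an odd function. Let $w=w_\gamma$ be the radial solution of $\Delta w=f(w)$ with $w(0)=\gamma>0$, and let $R_\gamma$ be its first zero.

This zero exists. Otherwise $z=rw$ would be positive and concave in $(0,+\infty)$, so that $w\ge w(1)/r$ for $r\ge1$. Then $-z''\ge w(1)^{q-1}r^{1-q}z$ with $q<3$, which contradicts Sturm's theorem. Since $w'(R_\gamma)<0$, the map $\gamma\mapsto R_\gamma$ is continuous. Note that $R_\gamma$ depends only on the values of $a$ in $[0,\gamma]$.

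\begin{Step}\label{StShoot}
If $a(t)$ is proportional to $t^{q-5}$ for large $t$, then $R_\gamma\to0$ as $\gamma\to+\infty$. If $a(t)$ is constant for large $t$, then $R_\gamma\to+\infty$.
\end{Step}

\begin{proof}[Proof of Step \ref{StShoot}]
In the first case, $f(t)=\alpha t^q$ for large $t$, with $\alpha>0$. So $\gamma^{-1}w_\gamma(\gamma^{(1-q)/2}\cdot)$ converges locally uniformly to the radial solution of $\Delta W=\alpha|W|^{q-1}W$ with $W(0)=1$. This function changes sign by the argument above. Hence $R_\gamma=O(\gamma^{(1-q)/2})$.

In the second case we use an estimate of Atkinson and Peletier \cite{AP}, whose proof we recall. Let $\Pi=r^3(w')^2+r^2ww'+\frac13r^3wf(w)$. By the equation and \eqref{F4}, a.e. in $(0,R_\gamma)$ we have
$$
\Pi'=\frac{r^3}3w'\big(wf'(w)-5f(w)\big)\ge0\,,\qquad\Big(\frac{-w'}{rw^3}\Big)'=\frac{3\Pi}{r^4w^4}\,.
$$
Since $\Pi(0)=0$, the function $-w'/(rw^3)$ is at least its limit at $0$, which is $f(\gamma)/(3\gamma^3)\ge c\gamma^2$. Integrating, we get $w^{-2}\ge\gamma^{-2}+c\gamma^2r^2$. In particular,
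\begin{equation}\label{APbound}
w\le C\min\big(r^{-1/2},(\gamma r)^{-1}\big)\quad\text{in }(0,R_\gamma)\,.
\end{equation}
For $\gamma\ge1$, \eqref{Interp} and $f(w)\le C\gamma^5$ give
$$
4\pi R_\gamma^2|w'(R_\gamma)|=\int_{B_0(R_\gamma)}f(w)\,dx\ge\frac c\gamma\,.
$$
In the present case \eqref{FormH} also gives $H(t)\le Ct^{q+1}$. So \eqref{Poho} and \eqref{APbound} yield
$$
\frac c{R_\gamma}\le\gamma^2R_\gamma^3w'(R_\gamma)^2=\gamma^2\int_0^{R_\gamma}H(w)r^2dr\le C\int_0^{R_\gamma}\min\big(r^{-1/2},(\gamma r)^{-1}\big)^{q-1}dr\,.
$$
If $R_\gamma$ stayed bounded along a sequence $\gamma\to+\infty$, the right-hand side would tend to $0$ by dominated convergence, since $q<3$. This is impossible.
\end{proof}

Finally we construct $a$, together with levels $T_0=1$ and $T_{j+1}\ge2T_j$. Suppose that $a$ is defined in $[0,T_j]$. If $j$ is even, we continue it by the constant $a(T_j)$, up to a level $T_{j+1}$ with $R_{T_{j+1}}\ge j$. If $j$ is odd, we continue it by $a(T_j)(t/T_j)^{q-5}$, up to a level $T_{j+1}$ with $R_{T_{j+1}}\le1/j$. Step \ref{StShoot} allows both choices. Each odd stage multiplies $a$ by at most $2^{q-5}$, so $a(t)\to0$ and \eqref{F2} holds. By continuity, for every $R>0$ there are arbitrarily large $\gamma$ with $R_\gamma=R$. The corresponding functions $w_\gamma$ solve \eqref{Eq} in $B_0(R)$. This proves part (ii) and Theorem \ref{Thm3}.\qed

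\end{document}
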